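# The exact complexity of random-subspace derivative-free optimization in every dimension $n\ge 8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cartis and Roberts proved that their random-subspace trust-region method reaches an $\epsilon$-stationary point in $O(\epsilon^{-2})$ iterations with high probability. Their theorem requires well-aligned subspaces to be sufficiently likely and the radius to expand sufficiently fast. We remove both conditions by a small change to the method, and we make the bound two-sided. For objectives on $\mathbb R^n$ with $L$-Lipschitz gradient and initial gap $G$, the method needs $O(nLG\epsilon^{-2})$ evaluations for every subspace dimension. No randomized algorithm improves on this by more than an absolute constant in any dimension $n\ge8$, even for nonlinear least squares. The matching lower bound was previously known only for $n\gtrsim\epsilon^{-2}\log(1/\epsilon)$. Our construction also shows that gradient descent is optimal among first-order methods already on $\mathbb R^8$.

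## 1. Introduction

Let $\mathcal F_n(L,G)$ be the class of functions $f:\mathbb R^n\to\mathbb R$ with $L$-Lipschitz gradient and $f(0)-\inf f\le G$. A point $x$ is *$\epsilon$-stationary* if $\|\nabla f(x)\|\le\epsilon$. Put
$$M=LG/\epsilon^2 .$$
For an iterative method, $K_\epsilon$ is the index of the first $\epsilon$-stationary iterate.

### Previous results

**Upper bounds.** The method RSDFO of Cartis and Roberts [1] works in the range of a random matrix $Q_k\in\mathbb R^{n\times p}$. This matrix is *aligned* if $\|Q_k^T\nabla f(x_k)\|\ge\alpha\|\nabla f(x_k)\|$. Suppose each new matrix is aligned with probability at least $1-\delta_S$. The main theorem of [1] (February 2021 version) gives $K_\epsilon=O(\epsilon^{-2})$ with probability $1-e^{-\Omega(\epsilon^{-2})}$, provided that
$$\delta_S<\frac1{1+C_4},\qquad \gamma_{\rm inc}>\min(\gamma_C,\gamma_F,\gamma_{\rm dec},\beta_F)^{-2}.\tag{1}$$
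The parameters are recalled in Section 2, and $C_4>0$ depends on them.

The published version gives $O(n^2\epsilon^{-2})$ evaluations. Chaudhry and Scheinberg [3] obtained $O(n\epsilon^{-2})$ with Haar-distributed subspaces; see also [4]. Cartis and Roberts [2] obtained the same order for RSDFO, again under conditions on the radius parameters.

**Lower bounds in high dimension.** Xia and Yuan [5] proved that $\Omega(nM)$ exact function values are necessary when $n\ge CM\log(2+M)$. For first-order methods, Carmon, Duchi, Hinder and Sidford [6] proved the bound $\Omega(M)$. They need $n=\Omega(M)$ for deterministic methods and $n=\widetilde\Omega(M^2)$ for randomized ones.

**Fixed dimension.** These lower bounds do not apply when $n$ is fixed and $\epsilon\to0$, and faster methods sometimes exist in that regime.

- With values and gradients, the deterministic complexity is $\Theta(\log(1/\epsilon))$ for $n=1$ [8] and $\Theta(\epsilon^{-1})$ for $n=2$ [7].
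- On the cube $[0,1]^n$, $O_n(\epsilon^{-2n/(n+2)})$ queries suffice for every $n$ [10].
- On $\mathbb R^n$ with fixed $n\ge3$, the best lower bound I know of for methods that see function values is the planar bound $\Omega(\epsilon^{-1})$; see the tables in [9].

Xia and Yuan ask whether linear dependence on the gap becomes optimal above some dimension threshold.

### New results

Section 2 defines RSDFO⁺, which is RSDFO with a floor on the radius and a simpler rule for reusing subspaces.

**Theorem 1 (the upper bound without (1)).** Let $f$ be continuously differentiable with $f(x_0)-\inf f\le G$. Suppose each new matrix in RSDFO⁺ is aligned with conditional probability at least $\omega>0$, given the past. Let $0<\alpha\epsilon\le\epsilon_C$. Then, for integers $K\ge2$,
$$K\ge C\,\frac{(\Delta_0+G/\Delta_0)^2}{(\omega\alpha\epsilon)^2}\quad\Longrightarrow\quad \Pr[K_\epsilon\ge K]\le e^{-\omega K/24}.$$
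The constant $C$ depends only on $\kappa_{\rm ef},\kappa_{\rm eg},\kappa_H,\mu,\eta_1$ and the factors $\gamma$.

For $0\le d\le n$, the *$d$-oracle* takes a point $x$ and $d$ directions. It returns $f(x)$ and the $d$ directional derivatives at $x$, exactly. Thus $d=0$ is derivative-free optimization and $d=n$ is first-order optimization. Algorithms may be arbitrary measurable, adaptive, randomized procedures. An output point counts as a query.

**Theorem 2 (the lower bound in every dimension $n\ge8$).** There are absolute constants $c,M_0>0$ with the following property. Let $n\ge8$, $0\le d\le n$ and $M\ge M_0$. For every algorithm using the $d$-oracle there is $f\in\mathcal F_n(L,G)$ such that, with probability at least $1-2^{-n}$, none of the first
$$c\,\frac{n}{d+1}\,\frac{LG}{\epsilon^2}$$
query points is $\epsilon$-stationary.

The function has bounded level sets. It has the least-squares form $f=\frac12\varrho^2$, where $\varrho>0$, $\|\nabla\varrho\|\le\sqrt L$, and $\nabla\varrho$ is $L\sqrt{2/G}$-Lipschitz. The bound also holds if the oracle is applied to the residual $\varrho$.

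**Corollary 3.** Let $n\ge8$ and $M\ge M_0$. The optimal worst-case number of $d$-oracle queries needed to reach an $\epsilon$-stationary point with probability $1/2$ on $\mathcal F_n(L,G)$ is $\Theta(nM/(d+1))$. For every $1\le p\le n$, a derivative-free implementation of RSDFO⁺ is optimal, with worst-case cost $\Theta(nM/p)$ iterations and $\Theta(nM)$ evaluations. All implied constants are absolute.

The order $n\epsilon^{-2}$ of the upper bound is known; what is new in Theorem 1 is the removal of (1). The principal result is Theorem 2:

- It lowers the dimension requirement from $M\log M$ to $8$.
- For fixed $n\ge8$, it raises the lower bound from $\epsilon^{-1}$ to the optimal $\epsilon^{-2}$.
- It answers the threshold question for exact oracles on $\mathcal F_n(L,G)$. The class in [5] additionally prescribes a bound on $\|\nabla f\|$.

The constants in Theorem 2 are very poor, and I have not optimized them. Dimensions $3\le n\le7$ remain open.

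## 2. The upper bound

The parameters satisfy
$$0<\Delta_0\le\Delta_{\max},\quad \gamma_C,\gamma_F,\gamma_{\rm dec}\in(0,1),\quad 1\le\gamma_{\rm inc}\le\bar\gamma_{\rm inc},\quad \epsilon_C,\mu>0,\quad 0<\eta_1\le\eta_2<1.$$
We keep the model assumptions of [1]. The model is $\hat m_k(s)=f(x_k)+g_k^Ts+\frac12s^TH_ks$ on $\mathbb R^p$, with $\|H_k\|\le\kappa_H$ and $\kappa_H\ge1$. It is *fully linear* if, for all $\|s\|\le\Delta_k$,
$$|f(x_k+Q_ks)-\hat m_k(s)|\le\kappa_{\rm ef}\Delta_k^2,\qquad \|Q_k^T\nabla f(x_k+Q_ks)-\nabla\hat m_k(s)\|\le\kappa_{\rm eg}\Delta_k .$$
Steps satisfy $\|s_k\|\le\Delta_k$ and
$$\hat m_k(0)-\hat m_k(s_k)\ge c_1\|g_k\|\min(\Delta_k,\|g_k\|/\kappa_H),\tag{2}$$
where $c_1\in[\frac12,1]$. As in [1], we take $0<\beta_F\le\sqrt{1+2c_1}-1$.

**Iteration $k$ of RSDFO⁺.** To *reject* means to set $x_{k+1}=x_k$.

1. If the previous iteration was rejected and its model was not fully linear, keep $Q_k=Q_{k-1}$ and build a fully linear model. Otherwise draw a new $Q_k$ and build any model.
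2. If $\|g_k\|<\epsilon_C$, and either $\|g_k\|<\Delta_k/\mu$ or the model is not fully linear, reject and put $\Delta'=\gamma_C\Delta_k$.
3. Otherwise compute $s_k$. If $\|s_k\|<\beta_F\Delta_k$, reject and put $\Delta'=\gamma_F\Delta_k$.
4. Otherwise let $\rho_k=\dfrac{f(x_k)-f(x_k+Q_ks_k)}{\hat m_k(0)-\hat m_k(s_k)}$. Accept $x_{k+1}=x_k+Q_ks_k$ if $\rho_k\ge\eta_1$, and reject if not. Put
$$\Delta'=\begin{cases}\min(\max(\gamma_{\rm inc}\Delta_k,\bar\gamma_{\rm inc}\|s_k\|),\Delta_{\max}),&\rho_k\ge\eta_2,\\ \max(\gamma_{\rm dec}\Delta_k,\|s_k\|),&\eta_1\le\rho_k<\eta_2,\\ \min(\gamma_{\rm dec}\Delta_k,\|s_k\|),&\rho_k<\eta_1.\end{cases}$$
5. In all cases set $\Delta_{k+1}=\max(\Delta',\Delta_0/\sqrt{k+2})$.

Steps 2–4 are those of [1]. The floor in step 5 resembles the predetermined step sizes of [13]. For direct search without a floor, a probability threshold like the one in (1) is necessary [12].

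**Proof of Theorem 1.** Put $\zeta=\alpha\epsilon$, $\gamma=\max(\gamma_C,\gamma_F,\gamma_{\rm dec})$, and
$$c_0=\min\Big(\mu,\frac1{\kappa_H},\frac{c_1(1-\eta_1)}{\kappa_{\rm ef}}\Big),\qquad \Delta_*=\frac{\zeta}{\kappa_{\rm eg}+1/c_0}.$$
Suppose $K_\epsilon\ge K$, and consider only iterations $k<K$.

*(i) Accepted iterations.* By (2), an accepted iteration decreases $f$ by at least $\eta_1c_1\|g_k\|\min(\Delta_k,\|g_k\|/\kappa_H)$. By step 2, either $\|g_k\|\ge\epsilon_C\ge\zeta$, or the model is fully linear and $\Delta_k\le\mu\|g_k\|$. Hence $\|g_k\|\ge\min(\zeta,\Delta_k/\mu)$. If $Q_k$ is aligned, then also $\|g_k\|\ge\zeta/(1+\mu\kappa_{\rm eg})$.

*(ii) An aligned, fully linear iteration with $\Delta_k\le\Delta_*$ is accepted.* We have $\|g_k\|\ge\zeta-\kappa_{\rm eg}\Delta_k\ge\Delta_k/c_0$, so step 2 does not reject. Put $\lambda=\|s_k\|/\Delta_k$. Then (2) and $\kappa_H\Delta_k\le\|g_k\|$ give $c_1\le\lambda+\lambda^2/2$, so $\lambda\ge\beta_F$. Finally, $|\rho_k-1|\le\kappa_{\rm ef}\Delta_k/(c_1\|g_k\|)\le1-\eta_1$.

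*(iii) Only $O((G+\Delta_0^2)/\zeta^2)$ iterations have $\Delta_k>\Delta_*$.* Since $\Delta_k\ge\Delta_0/\sqrt{k+1}$, we always have $\Delta_{k+1}\le\bar\gamma_{\rm inc}\Delta_k$, and rejections do not increase the radius. By (i), only $O(G/\zeta^2)$ accepted iterations have $\Delta_k\ge\gamma\Delta_*/\bar\gamma_{\rm inc}$.

The potential $\phi_k=\log\max(1,\Delta_k/(\gamma\Delta_*))$ can increase only at those iterations, each time by at most $\log\bar\gamma_{\rm inc}$. It decreases by at least $\log(1/\gamma)$ at each rejection with $\Delta_k>\Delta_*$, unless $\Delta_0/\sqrt{k+2}>\gamma\Delta_*$. The number of these exceptions and $\phi_0$ are both at most $(\Delta_0/(\gamma\Delta_*))^2$. Since $\phi_k\ge0$, the claim follows.

*(iv) Counting aligned draws.* By (ii) and step 1, an aligned draw at an iteration $k\le K-2$ with $\Delta_k\le\Delta_*$ produces an accepted step before the next draw. That step has radius between $\Delta_0/\sqrt K$ and $\Delta_*$. By (i), it decreases $f$ by $\Omega(\zeta\Delta_0/\sqrt K)$.

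Put $R=(\Delta_0+G/\Delta_0)/\zeta$. Together with (iii), this bounds the number of aligned draws at iterations $k\le K-2$ by $O(R^2+R\sqrt K)$. For $C$ large, this is less than $\omega K/6$.

On the other hand, the first $\lfloor K/2\rfloor\ge K/3$ draws all occur at iterations $k\le K-2$. The number of aligned draws among them stochastically dominates $\mathrm{Bin}(\lfloor K/2\rfloor,\omega)$. By Chernoff's bound, it is less than $\omega K/6$ with probability at most $e^{-\omega K/24}$. ∎

**Proof of Corollary 3, given Theorem 2.** Let $Q_k$ be Haar-distributed with orthonormal columns. For a unit vector $v$, the variable $Z=\|Q_k^Tv\|^2$ has mean $p/n$ and second moment $\frac{p(p+2)}{n(n+2)}\le3(p/n)^2$. The Paley–Zygmund inequality therefore allows $\alpha^2=p/(2n)$ and $\omega=1/12$.

Apply RSDFO⁺ to $f/L$ with $x_0=0$, $\Delta_0=\sqrt{G/L}$, $\epsilon_C\ge\epsilon/L$ and $H_k=0$. Compute $g_k$ by forward differences of length $\Delta_k/\sqrt p$. Its error is at most $\Delta_k/2$, so the model is fully linear with $\kappa_{\rm ef}=1$ and $\kappa_{\rm eg}=3/2$.

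Theorem 1 gives $O(nM/p)$ iterations, each using at most $p+1$ evaluations. For $d\ge1$, take $p=d$ and obtain $g_k$ from one query. The lower bounds follow from Theorem 2. ∎

## 3. The hard functions

Write $m=n-1\ge7$ and $x=(t,y)\in\mathbb R\times\mathbb R^m$. We call $t$ *time*. As in [7, 10, 11], the function descends along a hidden valley. The use of a clock coordinate is familiar from lower bounds for local search [14].

The obstacle is that a valley of depth $T$ must have width about $\sqrt T$, so it can hide only about $\sqrt T$ turns. We therefore repeatedly widen the valley into a room and start a new, shallow valley on its floor. Nesting these rooms gives $\Omega(T)$ hidden turns.

### 3.1 The schedule

Let $D_j=2^{1000(5/4)^j}$ for $j\ge-1$, so that $D_{j-1}=D_j^{0.8}\le D_j/100$. Put $b_0=0$, $T_0=2+3D_0$ and $N_0=1$. For $j\ge1$, put
$$b_j=\Big\lfloor\frac{D_j^{1.26}}{D_j+T_{j-1}}\Big\rfloor,\qquad T_j=2+3D_j+b_j(D_j+T_{j-1}),\qquad N_j=1+b_j(1+N_{j-1}).$$
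Directly from the definitions, $T_j\le2D_j^{1.26}$. For $j\ge1$ it follows that $D_j+T_{j-1}\le3D_j^{1.008}\le D_j^{1.26}/2$. Hence $b_j\ge1$ and $T_j\ge D_j^{1.26}/2$. For all $j\ge0$,
$$N_j+1\le T_j\le2D_j^{1.26},\qquad \sqrt{2T_{j+1}}\le2D_j^{0.7875}\le D_{j-1}.\tag{3}$$

A *block of level $j$* is a time interval consisting of the following, in order:

1. a SPLIT phase of length $2$;
2. a WIDEN phase of length $D_j$;
3. $b_j$ repetitions of a MOVE phase of length $D_j$ followed by a block of level $j-1$, called a *child*;
4. a last MOVE phase of length $D_j$;
5. a CLOSE phase of length $D_j$.

The phases listed here are the block's *own* phases. The block has length $T_j$ and contains $N_j$ moves, counting those of its descendants. Intervals are closed on the left and open on the right.

The *root* is a block of level $J\ge1$ starting at time $0$, with three changes:

- It has only $b$ children, where $1\le b\le b_J$.
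- Its SPLIT is replaced by a START phase on $(-\infty,2)$.
- Its CLOSE is replaced by a STOP phase on $[\tau,\infty)$.

Here $\tau=2+2D_J+b(D_J+T_{J-1})\le T_J$. The total number of moves is $N=1+b(1+N_{J-1})$.

We have $T_j\le b_j(T_{j-1}+5D_j)$ and $N_j\ge b_jN_{j-1}$, and likewise for $\tau$, $N$ and $b$. Therefore
$$\tau/N\le C_0:=T_0\prod_{j\ge1}(1+5D_j/T_{j-1})<\infty.\tag{4}$$
The product converges because $D_j/T_{j-1}\le2D_{j-1}^{-0.01}$ for $j\ge2$.

As $(J,b)$ varies, the available values of $N$ start at $3$ and are unbounded. Consecutive values differ by a factor of at most $2$.

### 3.2 The path

Let $u_1,\dots,u_N$ lie in the unit ball of $\mathbb R^m$. Number the moves $1,\dots,N$ in time order. The *entrance index* of a block is the number of the move just before it; for the root it is $0$.

Define points $z_k$ recursively, starting from $z_0=0$. A block $B$ with entrance index $e$ has *centre* $c_B=z_e$. If move $k$ is an own phase of a block $B$ of level $j$, put
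$$z_k=c_B+D_ju_k .$$
In a phase of length $D_j$ starting at $t_0$, write $\theta=3s^2-2s^3$, where $s=(t-t_0)/D_j$. Then $0\le\dot\theta\le3/(2D_j)$ and $|\ddot\theta|\le6/D_j^2$. Also $\dot\theta=0$ at both ends of the phase.

Let $v(t)=(1-\theta)z_{k-1}+\theta z_k$ during move $k$, and let $v$ be continuous and locally constant outside the moves. In the own phases of a block $B$ of level $j$,
$$\|v-c_B\|\le D_j+D_{j-1},\qquad\|\dot v\|\le4,\qquad\|\ddot v\|\le13/D_j.\tag{5}$$

### 3.3 The function

For $s\in\mathbb R$ and $a,r\ge0$, define
$$\psi(s)=\begin{cases}0,&s\le0,\\ s^2,&0\le s\le1,\\ 2s-1,&s\ge1,\end{cases}\qquad S(a,r)=\begin{cases}2r^2-r^4/a,&r^2<a,\\ a,&r^2\ge a.\end{cases}$$
Thus $S(a,\cdot)$ is a well of *depth* $a$ and radius $\sqrt a$. For $a>0$, put $\nu=(1-r^2/a)_+$. Then
$$S_r=4r\nu,\qquad S_a=(1-\nu)^2,\qquad 0\le S\le\min(a,2r^2).\tag{6}$$

Let $B$ be a block of level $j$ with starting time $t_B$, and put $a_B(t)=\psi(t-t_B)$. If $B$ has parent $P$, put $A_B=2(t_B-t_P)$. Then $a_P-a_B=A_B$ for $t\ge t_B+1$.

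Let $w_B(s)=S(A_B,s_+)$ if $B$ has a parent, and let $w_B=\psi$ for the root. The *wall* of $B$ is
$$W_B(y)=w_B(\|y-c_B\|-2D_j).$$
With $r=\|y-v(t)\|$, define $h_B(t,y)$ for $t\in B$ as follows.

| Part of $B$ | $h_B(t,y)$ |
|---|---|
| START | $\psi(r)+S(a_B,r)$ |
| SPLIT | $S(a_P-a_B,r)+S(a_B,r)$ |
| WIDEN | $w_B(r-2D_j\theta)+S(a_B,r)$ |
| MOVE | $W_B(y)+S(a_B,r)$ |
| child $B'$ | $W_B(y)+h_{B'}(t,y)$ |
| CLOSE | $(1-\theta)\big(W_B(y)+S(a_B,r)\big)+\theta S(a_P,r)$ |
| STOP | $W_B(y)+S(a_B-\psi(t-\tau),r)+\psi(t-\tau)$ |

Put $h=h_{\rm root}$ and
$$F(t,y)=h(t,y)-t .$$

Every depth $a(t)$ in an own phase of $B$, including $A_B$, satisfies
$$a\le2T_{j+1}\le D_{j-1}^2,\qquad0\le\dot a\le2\min(1,\sqrt a),\qquad|\ddot a|\le2\ \text{ a.e.}\tag{7}$$
All depths are at least $3$, except for $a_B$ during START and SPLIT.

We will use three locality properties.

- **(L1)** In an own phase of $B$, every term $S(a,r)$ equals $a$ when $r\ge D_{j-1}$. Also $W_B=0$ when $r\le2D_{j-1}$. This follows from (5) and (7).
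- **(L2)** If $B$ has parent $P$ and $\|y-c_B\|\ge3D_j$, then $h_B=a_P$ throughout $B$. In own phases, all wells and walls take their maximal values there. During a child $B'$, we have $W_B=A_B$, and $h_{B'}=a_B$ by induction on the level.
- **(L3)** The walls of all proper ancestors of $B$ vanish on the ball $\|y-c_B\|\le3D_j$. Indeed, this ball lies in the ball of radius $2D_{j+1}$ about $c_P$, and we can iterate.

**Lemma 4.** The gradient of $F$ is $L_0$-Lipschitz, for an absolute constant $L_0$. Moreover $F(0)=0$, $F\ge-(C_0+1)N$, and $F$ has bounded level sets.

*Proof.* For $a>0$, the function $\Sigma(a,y)=S(a,\|y\|)$ has a locally Lipschitz gradient. Almost everywhere,
$$|\Sigma_a|\le1,\quad\|\nabla_y\Sigma\|\le4\sqrt a,\quad\|\nabla_y^2\Sigma\|\le8,\quad\|\nabla_y\Sigma_a\|\le4/\sqrt a,\quad|\Sigma_{aa}|\le2/a .$$
By the chain rule, (5) and (7), each term $\Sigma(a(t),y-v(t))$ has Hessian $O(1)$ in operator norm. Its value and gradient tend to zero uniformly in $y$ as $a(t)\to0$.

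The remaining terms that depend on $y$ have the form $w(\|y-c_B\|-s(t))$, where $s\ge0$, $0\le\dot s\le3$ and $|\ddot s|\le12/D_j$. The profile satisfies $|w''|\le8$ and $0\le w'(z)\le4\min(z_+,D_j)$. These terms therefore also have Lipschitz gradients with an absolute constant, as does $\psi(t-\tau)$.

In CLOSE, the two interpolated functions differ by $O(D_j^2)$, and their gradients differ by $O(D_j)$. The bounds on $\dot\theta$ and $\ddot\theta$ again give a Hessian $O(1)$.

Now consider $h$ during an own phase of $B$. It is $h_B$ plus the walls of the proper ancestors of $B$. The wall of a non-root block of level $i$ is nonconstant only at distances between $2D_i$ and $3D_i$ from its centre. By (L3), at most one ancestor wall is nonconstant near any given point. So the Hessian bound does not depend on the number of levels.

At each junction of phases, the adjacent formulas have the same value and gradient. This follows from the table, because $\dot\theta=0$ at the ends of a phase, $\psi(0)=\psi'(0)=0$, and $a_P-a_B=A_B$ near the end of SPLIT. Hence $\nabla F$ is globally Lipschitz with an absolute constant.

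Finally, the table gives $F(0)=0$ and
$$F(t,y)\ge-t+\psi(t-\tau)+\psi(\|y\|-2D_J).$$
The right side is coercive and at least $-\tau-1/4$. Now use (4). ∎

**Lemma 5.** We have $\|\nabla F\|>1/6$ outside the target set
$$\mathcal T=\{(t,y):t\ge\tau,\ \|y-z_N\|<1\}.$$

*Proof.* Put $\sigma=\|\nabla_yh\|$. We prove
$$\partial_th+5\sigma\ge2\ \ \text{if }r\ge1,\qquad\qquad\partial_th\le5\sigma\ \ \text{if }r\le1\text{ and }t<\tau.\tag{8}$$
Since $\partial_tF=\partial_th-1$, either inequality gives $|\partial_tF|+5\sigma\ge1$. Hence $\|\nabla F\|\ge1/\sqrt{26}>1/6$.

By (6) and (7), each positive depth satisfies the following.

- **(S1)** If $r\ge1$, then $\dot aS_a+S_r\ge\dot a(1-2\nu)+4\nu\ge\dot a$.
- **(S2)** We have $0\le\dot aS_a\le2r$, because $S_a=\min(1,r/\sqrt a)^4\le r/\sqrt a$.
- **(S3)** If $r\le1$ and $a\ge2$, then $S_r\ge2r$.

Let $t$ lie in an own phase of a block $B$ of level $j$. If $B$ is not the root and $\|y-c_B\|\ge3D_j$, then $r>1$, and $\partial_th=2$ by (L2). Otherwise (L3) lets us replace $h$ by $h_B$. We check each phase.

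*START.* Here $\sigma\ge\psi'(r)=2\min(r,1)$ and $0\le\partial_th\le2r$. Both parts of (8) follow.

*SPLIT.* The rates of the two depths sum to $2$, and both $y$-gradients point radially outward. For $r\ge1$, (S1) gives $\partial_th+\sigma\ge2$. For $r\le1$, (S2) and (S3) give $\partial_th\le4r\le2\sigma$.

*WIDEN.* Here $\sigma=w_B'+S_r$ and $2S_a-3w_B'\le\partial_th\le2S_a$. Apply (S1)–(S3).

In the remaining three phases, first suppose $r>D_{j-1}$. By (L1), $\partial_th=2$ in MOVE and STOP. In CLOSE, $\partial_th=2+\dot\theta(A_B-W_B)\ge2$. So we may assume $r\le D_{j-1}$, and then $W_B$ vanishes nearby.

*MOVE.* Here $\sigma=S_r$, and $|\partial_th-2S_a|\le4\sigma$ by (5). Apply (S1)–(S3).

*CLOSE.* Let a bar denote the average over the depths $a_B$ and $a_P$ with weights $1-\theta$ and $\theta$. Then $\sigma=\overline{S_r}$ and $\partial_th=2\overline{S_a}+E$, where
$$E=\dot\theta\,\big(S(a_P,r)-S(a_B,r)\big)\in[0,2r^2].$$
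For $r\ge1$, apply (S1). For $r\le1$, we get $\partial_th\le4r\le2\sigma$.

*STOP.* The depth has rate $2-\psi'(t-\tau)$, and the last term adds $\psi'(t-\tau)$ to $\partial_th$. For $r\ge1$, (S1) gives $\partial_th+\sigma\ge2$. ∎

## 4. No algorithm finds the target quickly

Now let $u_1,\dots,u_N$ be independent and uniform in the unit ball. Write $u_{\le k}=(u_1,\dots,u_k)$.

Let $\iota(t)$ be the number of moves that begin at or before $t$. On the phase containing $t$, both $F$ and $\nabla F$ depend only on $u_{\le\iota(t)}$. The next two lemmas describe what a query reveals beyond $u_{\le k}$.

**Lemma 6.** Suppose $\iota(t)=k+1$. The answer of the $d$-oracle at $(t,y)$ is determined by $u_{\le k}$, the norm $\|u_{k+1}\|$, and $d+2$ inner products of $u_{k+1}$ with vectors determined by the query and $u_{\le k}$.

*Proof.* On this phase, $v=\bar v(t)+\lambda(t)u_{k+1}$, where $\bar v$ depends only on $u_{\le k}$ and $\lambda$ is deterministic. Every wall $W_B$ in the formula for $F$ belongs to a block with entrance index at most $k$. So $u_{k+1}$ enters only through
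$$r^2=\|y-\bar v\|^2-2\lambda\langle y-\bar v,u_{k+1}\rangle+\lambda^2\|u_{k+1}\|^2 .$$
It suffices to know its norm and its inner products with $y-\bar v$, with $d\bar v/dt$, and with the $y$-components of the $d$ directions. ∎

**Lemma 7.** Suppose $i=\iota(t)\ge k+2$. There are a level $j\ge0$, an index $e$ with $k<e\le i$, and coefficients $\lambda_1,\dots,\lambda_i$, all depending only on $(k,t)$, with the following properties. Put $\xi=\sum_{l\le i}\lambda_lu_l$.

1. We have $\lambda_e\ge D_j/2$ and $i-k\le N_j+1$.
2. If $\|y-\xi\|>3D_{j-1}$, the oracle's answer equals a *default answer* that depends only on the query and $u_{\le k}$.
3. If $t\ge\tau$, then $\xi=z_N$.

*Proof.* Let $B$ be the smallest block that contains $t$ and has entrance index at most $k$. Let $\ell$ be its level. The walls of $B$ and its ancestors depend only on $u_{\le k}$. Moves $k+1,\dots,i$ all lie in $B$, so $i-k\le N_\ell$. Since $i>k$, the time $t$ is not in the START, SPLIT or WIDEN phase of $B$.

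*Case 1: $t$ lies in a child $B'$.* By minimality of $B$, the entrance index $e$ of $B'$ exceeds $k$. Take $j=\ell$ and $\xi=c_{B'}=c_B+D_\ell u_e$. Property 2 follows from (L2).

In the remaining cases $t$ lies in an own phase of $B$, and we take $\xi=v(t)$. The default answer is obtained by replacing each well $S(a,r)$ by $a$. When $j=\ell$, property 2 follows from (L1).

*Case 2: the phase is CLOSE, STOP, or a MOVE with $\theta\ge1/2$.* Take $j=\ell$ and $e=i$.

*Case 3: the phase is a MOVE with $\theta<1/2$.* Since $i-1>k$, move $i-1$ lies in $B$. It is therefore the last move of a child $B'$. If $e'$ is the entrance index of $B'$, then
$$v(t)=c_B+(1-\theta)\big(D_\ell u_{e'}+D_{\ell-1}u_{i-1}\big)+\theta D_\ell u_i .$$
If $e'>k$, take $j=\ell$ and $e=e'$.

Otherwise take $j=\ell-1$ and $e=i-1$. Moves $k+1,\dots,i-1$ then lie in $B'$, so $i-k\le N_j+1$. The only well in this phase has depth $a_B\le2T_\ell\le D_{j-1}^2$, by (3). This gives property 2. ∎

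**Lemma 8.** Let $m\ge16$, and let $u$ be uniform in the unit ball of $\mathbb R^m$. Suppose $w$ is computed from $\|u\|$ and at most $m/8$ adaptively chosen inner products with $u$. Then, for $0<\delta\le1$,
$$\Pr[\|u-w\|\le\delta]\le(2\delta)^{m/2}.$$

*Proof.* Treat $w$ as one more measurement direction. After Gram–Schmidt and padding, we have $s=\lfloor m/8\rfloor+1\le m/2$ adaptively chosen orthonormal directions whose span contains $w$.

Given $\|u\|$ and the measurements so far, the unmeasured component of $u$ is uniform on a sphere in the orthogonal complement of the measured directions. This follows by induction from rotation invariance. Hence $\|u\|$ and the $s$ measurements have the same joint law as for the first $s$ coordinate directions.

Let $\mathbb B^l$ be the unit ball of $\mathbb R^l$. The probability that $u$ is within $\delta$ of the span is at most
$$\frac{\operatorname{vol}(\mathbb B^s\times\delta\mathbb B^{m-s})}{\operatorname{vol}(\mathbb B^m)}\le2^{m/2}\delta^{m-s}\le(2\delta)^{m/2},$$
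because $\mathbb B^s\times\mathbb B^{m-s}\subset\sqrt2\,\mathbb B^m$. ∎

**Proposition 9.** Let $q=1+\lfloor m/(8(d+2))\rfloor$. For any deterministic algorithm, the probability that one of its first $qN/6$ queries to $F$ lies in $\mathcal T$ is at most $2^{-n}$.

*Proof.* We may assume the algorithm never stops querying.

*Rounds.* Divide the run into rounds. Each round has a *frontier* $k$, initially $0$. A query $(t,y)$ is *far* if $\iota(t)\ge k+2$. A far query is a *hit* if $\|y-\xi\|\le3D_{j-1}$, in the notation of Lemma 7.

A round ends at its first hit, and the frontier then becomes $\iota(t)$. If $q$ queries pass without a hit, the round ends and the frontier becomes $k+1$. We stop counting rounds when the frontier reaches $N$. This is only bookkeeping: the algorithm always receives true answers.

*Simulations.* Far queries that miss still carry information about later vectors. To avoid conditioning on them, we define a separate simulation for each fixed $k\in\{0,\dots,N-1\}$.

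Simulation $k$ runs the algorithm and the bookkeeping with one change. Every far query with $\iota(t)>k$ is declared not to be a hit, and receives the default answer for the current frontier.

The simulated frontier cannot jump over $k$, so there is a simulated round with frontier $k$. Everything before that round depends only on $u_{\le k}$. The round itself has exactly $q$ queries. Let $X_k$ be the sum of $\iota(t)-k$ over those of its queries that actually satisfy the definition of a hit.

Suppose the true run has a round with frontier $k$. Then no earlier hit had $\iota(t)>k$. By Lemma 7, simulation $k$ agrees with the true run up to and including the last query point of that round. So if that round ends in a hit, it advances the frontier by at most $X_k$.

*Bounding $\mathbb EX_k$.* Put $\kappa=\max(7,m/2)\le m$ and $\delta_j=6D_j^{-0.2}$. Fix one of the $q$ queries in the simulated round, and fix a level $j$. A hit of level $j$ with index $e$ implies
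$$\|u_e-w\|\le\delta_j,\qquad\text{where}\quad w=\frac1{\lambda_e}\Big(y-\sum_{l\ne e}\lambda_lu_l\Big).$$

First consider hits with $e\ge k+2$. Conditioning on $u_{\le k+1}$ fixes the query and $e$. The vector $u_e$ is then uniform and independent of $w$. These hits have probability at most $\delta_j^m$.

Next consider hits with $e=k+1$, and condition on all $u_l$ with $l\ne k+1$.

- If $q=1$, the query and $w$ are fixed, so the probability is at most $\delta_j^m$.
- If $q\ge2$, then $m\ge16$ and $\kappa=m/2$. By Lemma 6, the query and $w$ are computed from $\|u_{k+1}\|$ and at most $(q-1)(d+2)\le m/8$ inner products. (Set $w=0$ unless the query is far with level $j$ and index $k+1$.) Lemma 8 bounds the probability by $(2\delta_j)^\kappa$.

Thus the query is a hit of level $j$ with probability at most $2(2\delta_j)^\kappa$. Such a hit contributes at most $N_j+1\le2D_j^{1.26}\le2D_j^{0.18\kappa}$ to $X_k$. The last inequality needs $\kappa\ge7$, which is why we require $n\ge8$.

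Since $D_j^{0.02}\ge2^{20+5j}$ and $q\le m$,
$$\mathbb EX_k\le4q\sum_{j\ge0}\big(12D_j^{-0.02}\big)^\kappa\le8m\,2^{-16\kappa}\le8m\,2^{-8m}\le2^{-n-1}.$$

*Conclusion.* Suppose one of the first $qN/6$ true queries lies in $\mathcal T$. It has $\iota(t)=N$. If the frontier is at most $N-2$, this query is a hit, by property 3 of Lemma 7. In every case, the frontier reaches $N$ no later than the end of that query's round.

Each round without a hit has $q$ queries and advances the frontier by one. At most $N/6+1\le N/2$ such rounds have begun by then. Hence $\sum_{k<N}X_k\ge N/2$. By Markov's inequality, this has probability at most $2^{-n}$. ∎

**Proof of Theorem 2.** Put $C_1=36L_0(C_0+1)$ and let $M_0\ge3C_1$. By Section 3.1, we can choose $(J,b)$ so that $M/(2C_1)\le N\le M/C_1$. Define
$$f(x)=2G+\frac{36L_0\epsilon^2}{L}\,F\Big(\frac{L}{6L_0\epsilon}\,x\Big).$$
By Lemma 4, $f\in\mathcal F_n(L,G)$, $f\ge G$, and $f$ has bounded level sets. By Lemma 5, every $\epsilon$-stationary point of $f$ rescales to a point of $\mathcal T$. Oracle queries to $f$ and to $F$ are equivalent.

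We have $q\ge m/(8(d+2))\ge n/(20(d+1))$. Proposition 9 therefore gives the claimed bound, with $c=1/(240C_1)$, for every deterministic algorithm and random $u_1,\dots,u_N$. For a randomized algorithm, average over its seed. By Fubini's theorem, some fixed choice of $u_1,\dots,u_N$ gives success probability at most $2^{-n}$.

Finally, put $\varrho=\sqrt{2f}\ge\sqrt{2G}$. A nonnegative function with $L$-Lipschitz gradient satisfies $\|\nabla f\|^2\le2Lf$. Hence $\|\nabla\varrho\|=\|\nabla f\|/\varrho\le\sqrt L$. The gradient $\nabla\varrho$ is locally Lipschitz, and almost everywhere
$$\|\nabla^2\varrho\|=\frac{\|\nabla^2f-\nabla\varrho\,\nabla\varrho^T\|}{\varrho}\le\frac{2L}{\sqrt{2G}}=L\sqrt{2/G}.$$
Since $\varrho>0$, the $d$-oracles for $f$ and $\varrho$ determine each other. ∎
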